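\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\def\d{{\rm d}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\N{\mathcal{N}}
\def\st{\mathfrak{t}}

\begin{document}
\title{Non-Uniqueness of Entropy Solutions to the One-Dimensional\\ Isentropic Euler Equations: Smooth Data and Stochastic Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that entropy solutions of the one-dimensional isentropic Euler equations are not unique, even for $C^\infty$ initial data. For every adiabatic exponent $\gamma>1$, we construct smooth data with a single point of vacuum whose classical solution branches, at its first singularity, into a continuum of global entropy solutions. Just after the branching, each solution is locally Lipschitz except for two Lax shocks. The entropy inequality holds for all convex weak entropy pairs. For general genuinely nonlinear pressure laws, the same branching occurs for bounded data away from the vacuum. For the data at the branching time, it persists under every stochastic force with sufficiently smooth space-dependent coefficients, so that both pathwise uniqueness and uniqueness in law fail for martingale entropy solutions. The mechanism is a parametric resonance of sound waves trapped between two strong shocks.
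\end{abstract}

\tableofcontents

\section{Introduction}
This paper deals with the uniqueness problem for the isentropic Euler equations on the line, with or without a random force:
\begin{equation}\label{E}
\begin{cases}
\d\rho+\partial_x m\,\d t=0,\\[1mm]
\d m+\partial_x\big(\frac{m^2}{\rho}+P(\rho)\big)\,\d t=\rho\sum_{k}\zeta_k(x)\,\d W_k(t),\\[1mm]
(\rho,m)|_{t=0}=(\rho_0,m_0).
\end{cases}
\end{equation}
Here $\rho$ is the density, $m=\rho u$ is the momentum, and $W_k$ are independent Brownian motions. The main example of a pressure law is the $\gamma$-law
\begin{equation}\label{gamma}
P(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma,\qquad \gamma>1,\quad \theta=\frac{\gamma-1}{2}.
\end{equation}

When $\zeta_k\equiv0$, global bounded entropy solutions for large data were obtained by compensated compactness in DiPerna \cite{DiP}, Ding-Chen-Luo and Chen \cite{DCL}, Lions-Perthame-Tadmor \cite{LPT}, and Lions-Perthame-Souganidis \cite{LPS}. General pressure laws were treated by Chen-LeFloch \cite{CL}. With noise, martingale entropy solutions were constructed by Berthelin-Vovelle \cite{BV} for the $\gamma$-law, and by Chen-Huang-Wang \cite{CHW} for general pressure laws and finite relative energy. These solutions satisfy an infinite family of entropy inequalities. Their uniqueness has been left open. As explained in \cite{BV}, this is why the stochastic theory yields only martingale solutions.

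Uniqueness is known for solutions of small total variation (see \cite{BG,CKV} and the references there) and for certain data of large variation \cite{BC}. It was extended to classes of small $L^\infty$ data by Bressan-Marconi-Vaidya \cite{BMV} and Cheng-Faile-Krupa \cite{CFK}. In the opposite direction, Bressan-Shen \cite{BS} gave a $3\times3$ system that is ill-posed for bounded data. Chen-Vasseur-Yu \cite{CVY} used convex integration to construct non-unique continuous weak solutions of some $2\times2$ systems, without an entropy inequality; see also Krupa \cite{Kr} for convex integration in the presence of one convex entropy. In two space dimensions, solutions of the isentropic Euler equations satisfying the energy inequality are not unique, even for Lipschitz or smooth data \cite{CDK,CKMS}. Those solutions are also built by convex integration.

Our aim is to show that uniqueness fails for \eqref{E} itself, under all the entropy inequalities used in the existence theory. For every $\gamma>1$, it fails for $C^\infty$ initial data (Theorem \ref{T1}). Near the branching time, the solutions are piecewise Lipschitz and have exactly two shocks, both of Lax type. Thus no admissibility condition that accepts classical shocks can restore uniqueness. We also show that a smooth noise does not prevent the branching (Theorem \ref{T2}).

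The idea of deducing non-uniqueness from an instability in similarity variables comes from the work of Jia-\v Sver\'ak \cite{JS}, Vishik \cite{Vi}, and Albritton-Bru\'e-Colombo \cite{ABC} on incompressible fluids. Reaching singular data from regular ones by a compression wave is as in \cite{CDK,CKMS}. The main task here is to find an unstable solution of one-dimensional gas dynamics without a force. The difficulties and our strategies are as follows.

\smallskip
(i) Shocks absorb sound. We let two dilute hypersonic streams collide. They form a thin dense layer between two strong shocks, which reflect sound almost perfectly. In the layer we place a standing wave of relative amplitude $\eps$, sustained by small variations of the streams. To leading order, perturbations of this wave obey a Mathieu equation and grow at a rate of order $\eps^2$. For sufficiently strong shocks, this beats the losses.

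(ii) The streams must be free of shocks back to the initial time, so their velocity must be almost constant. We arrange this by adding a second harmonic to the standing wave and by defining the shocks through the mass and momentum potentials.

(iii) An exactly self-similar oscillation is not $C^\infty$. We therefore let the amplitudes tend to zero like powers of $1/|\log t|$ as $t\to0$. Backward in time, the flow is then a rarefaction which makes the oscillations flat at the vacuum point. The constants in our estimates grow only like powers of $|\log t|$, while the instability gains a power of $t$.

\smallskip
The paper is organized as follows. In \S\ref{S2}, we state the main theorems. In \S\ref{S3}, we construct the background solution, and in \S\ref{S4} we prove its linear instability. The nonlinear estimates, with a force, are obtained in \S\ref{S5}. Theorem \ref{T2} is proved in \S\ref{S6}, and Theorem \ref{T1} in \S\ref{S7}.

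\section{Mathematical Problems and Main Theorems}\label{S2}

\subsection{The Pressure Law and Entropy Functions}
We assume that $P\in C^\infty(0,\infty)$, $P(0+)=0$, and
\begin{equation}\label{P}
P'>0,\qquad 2P'+\rho P''>0,\qquad \sup_{0<\rho\le1}\Big(P'+\frac{\rho|P''|}{P'}\Big)<\infty.
\end{equation}
This covers \eqref{gamma}, the isothermal law, and all smooth pressure laws in the class of \cite{CHW}. Set $U=(\rho,m)$, $F(U)=(m,\frac{m^2}{\rho}+P)$, and $c=\sqrt{P'}$. Let $K(\rho)$ be a primitive of $c/\rho$. The Riemann invariants and the characteristic speeds are
$$
w_\pm=u\pm K,\qquad \lambda_\pm=u\pm c.
$$
For the $\gamma$-law we take $K=\rho^\theta$, so that $c=\theta K$.

An entropy pair satisfies $\nabla q=\nabla\eta\,\nabla F$. For solutions whose density is bounded below, we use \emph{all} $C^2$ pairs on $\{\rho>0\}$ with $\eta$ convex in $U$. Vacuum will occur only for the $\gamma$-law. In that case we use all the convex weak entropy pairs of \cite{LPT}:
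\begin{equation}\label{weak}
(\eta,q)=\rho\int_{-1}^1(1,\,u+\theta\rho^\theta r)\,\mathfrak h(u+\rho^\theta r)\,(1-r^2)^{\frac{3-\gamma}{2(\gamma-1)}}\,\d r,
\qquad \mathfrak h\in C^2(\R)\ \text{convex}.
\end{equation}

\subsection{Stochastic Forcing and Notions of Solution}
We assume that $\sum_k\|\zeta_k\|_{C^2_b(\R)}<\infty$. This includes the model noise of \cite[Remark 2.1]{CHW}. Put
$$
B(t,x)=\sum_k\zeta_k(x)W_k(t).
$$
By the Kolmogorov criterion, $t\mapsto B(t)\in C^2_b$ is almost surely H\"older continuous of every order less than $\frac12$.

\begin{definition}\label{D1}
A local martingale entropy solution of \eqref{E} consists of a stochastic basis with Brownian motions $W_k$, a stopping time $\st>0$, and an adapted process $U\in C([0,\st];L^1_{\rm loc})$ with bounded $(\rho,u)$ and $U(0)=U_0$, such that almost surely
\begin{align}
\int_\R\eta(U)\varphi\,\d x\,\Big|_{t=0}^{t=\st}
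\le{}&\int_0^{\st}\!\!\int_\R\Big(\eta\varphi_t+q\varphi_x+\frac12\rho^2\partial_m^2\eta\sum_k\zeta_k^2\,\varphi\Big)\d x\d t\nonumber\\
&+\sum_k\int_0^{\st}\!\!\int_\R\rho\,\partial_m\eta\,\zeta_k\varphi\,\d x\,\d W_k\label{EI}
\end{align}
for each of the above entropy pairs and each $0\le\varphi\in C_c^\infty([0,\infty)\times\R)$. If $\zeta_k\equiv0$, $U$ is deterministic, and $\st=\infty$, we call $U$ a global entropy solution.
\end{definition}

The choices $\eta=\pm\rho$ and $\eta=\pm m$ give the weak form of \eqref{E}. Where the solution is regular, the functions $\tilde w_\pm=w_\pm-B$ satisfy a system without stochastic integrals:
\begin{equation}\label{path}
\partial_t\tilde w_\pm+\big(\lambda_\pm(\tilde w)+B\big)\big(\partial_x\tilde w_\pm+\partial_xB\big)=0.
\end{equation}

\begin{definition}
A bounded pair $(\rho,u)$ on $[0,T]\times\R$ is a two-shock solution if there are curves $X_-<X_+$ of class $C^1((0,T])$, with $X_\pm(0+)=0$, such that{\rm:}
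\begin{itemize}
\item[\rm(i)] In the closure of each of the three regions bounded by these curves, with the origin removed, $\rho>0$ and $\tilde w_\pm$ are locally Lipschitz solutions of \eqref{path}.
\item[\rm(ii)] The Rankine-Hugoniot conditions and the strict Lax inequalities hold, for the first family on $X_-$ and for the second family on $X_+$.
\end{itemize}
\end{definition}

\subsection{Main Theorems}

\begin{theorem}\label{T1}
Let $P$ be the $\gamma$-law with any $\gamma>1$, let $\zeta_k\equiv0$, and let $\rho_\infty>0$. There exist initial data with
$$
\rho_0,\ \rho_0^\theta,\ u_0\in C^\infty(\R),\qquad \rho_0(x)>0\ \text{ for } x\ne0,\qquad (\rho_0,u_0)=(\rho_\infty,0)\ \text{ for large }|x|,
$$
for which \eqref{E} has a family $(U^\mu)_{\mu\in[-1,1]}$ of pairwise distinct global entropy solutions. Moreover, there are $T_1,T>0$ such that{\rm:}
\begin{itemize}
\item[\rm(i)] All $U^\mu$ coincide for $t\le T_1$ and are $C^\infty$ for $t<T_1$.
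\item[\rm(ii)] The functions $U^\mu(T_1+\cdot)$ are pairwise distinct two-shock solutions on $[0,T]$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
Let $\rho_\infty>0$. In each of the following two cases, there exist $T>0$ and a datum $U_0$, smooth with positive density for $x\neq0$ and equal to $(\rho_\infty,0)$ for large $|x|$, with the stated additional property.
\begin{itemize}
\item {\rm Case I:} $P$ is any pressure law satisfying \eqref{P}. Then $\rho_0$, $1/\rho_0$, and $u_0$ are bounded.
\item {\rm Case II:} $P$ is the $\gamma$-law. Then $\rho_0^\theta$ and $u_0$ are continuous and of bounded variation.
\end{itemize}
For every noise with $\sum_k\|\zeta_k\|_{C_b^2}<\infty$ and every $\mu\in[-1,1]$, problem \eqref{E} has a local martingale entropy solution $U^\mu$ with this datum and with
\begin{equation}\label{stop}
\st=T\wedge\inf\{t>0:\ \|B(t)\|_{C^2_b}>t^{1/3}\}.
\end{equation}
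Its paths are two-shock solutions. The laws of the processes $U^\mu(\cdot\wedge\st)$ are mutually singular, and any two of the solutions can be realized on one stochastic basis with the same Brownian motions. If $\zeta_k\equiv0$, the solutions are deterministic.
\end{theorem}

\begin{remark}
Thus pathwise uniqueness and uniqueness in law both fail. There is no conflict with the uniqueness results quoted in the introduction. In Case I, the datum has large oscillation and infinite variation. In Case II, it touches the vacuum at $x=0$, and the density ratio across the shocks is unbounded as $t\to0$.
\end{remark}

\begin{remark}
Theorem \ref{T2} is local in time, and its data are not smooth at the origin. We do not decide whether uniqueness can fail for smooth data with strictly positive density, nor which of the solutions are vanishing viscosity limits.
\end{remark}

Throughout the paper, $\tau=\log t\le-2$. We write
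$$
f\prec g\qquad\text{if}\qquad |f|\le C|\tau|^{C}g\quad\text{for some constant } C.
$$

\section{The Background Solution}\label{S3}
In \S\ref{S3}--\S\ref{S4}, there is no force.

\subsection{Choice of the Parameters}
Write $n=(\rho c)^{-1/2}$ as a function $\N(K)$. By \eqref{P}, $\N'<0$. The function $\N$ is not concave, because $\N\ge C^{-1}\rho^{-1/2}$ while $|K|\le C|\log\rho|$ as $\rho\to0$. Hence we can fix $\rho_1$, with $K_1=K(\rho_1)$ and $P_1=P(\rho_1)$, such that
$$
\N(K_1)=1,\qquad n_1:=\N'(K_1)<0,\qquad n_2:=\N''(K_1)>0.
$$
The first condition is achieved by changing the unit of mass. For the $\gamma$-law no such change is needed, and $\N=(K/K_1)^{-N}$ with $N=\frac{\gamma+1}{2(\gamma-1)}$. In that case, multiplying $K$ by $a$ multiplies $c,n,\rho,P$ by $a,\,a^{-N},\,a^{2N-1},\,a^{2N+1}$, respectively.

We use functions $\eps,a,\nu,E$ of a variable $s\le s_*$, where $s_*\in2\pi\mathbb Z$. They are related by
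\begin{equation}\label{nu}
\nu=\tfrac29n_2\eps^2,\qquad E'=\nu E,
\end{equation}
and are chosen as follows.
\begin{itemize}
\item Case I: $\eps$ is a small constant, $a\equiv1$, $E=e^{\nu s}$, and $s_*=0$. All powers of $a$ are read as $1$.
\item Case II: $\eps=|s|^{-2/5}$, $a=|s|^{-1}$, $E=\exp(-\frac{10}{9}n_2|s|^{1/5})$, and $s_*$ is large and negative.
\end{itemize}
In this section, $O(\eps^k)$ denotes a smooth function which, together with each of its derivatives, is bounded by a constant times $\eps(s)^k$. The constants are independent of $s$ and of the constant $\eps$ of Case I. A quantity is $o(1)$ if it tends to zero with $\eps$. In both cases, $\eps'/\eps$ and $a'/a$ are $O(\eps^{5/2})$, and
\begin{equation}\label{int}
\int_{-\infty}^s a^j\eps^kE\,\d s'=(1+o(1))\,a^j\eps^kE/\nu\qquad\text{for fixed } j,k.
\end{equation}

\subsection{The Standing Wave}
Let $\alpha=s-\xi$ and $\beta=s+\xi$, with $|\xi|\le2$. We prescribe
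\begin{equation}\label{k}
w_+=2k(\alpha),\qquad w_-=-2k(\beta),\qquad
k(s)=a\Big(\frac{K_1}{2}+\eps\sin s+\frac{n_2}{4n_1}\eps^2\cos2s\Big).
\end{equation}
Then $u=a\,O(\eps)$ and
\begin{equation}\label{K}
K=a\Big(K_1+2\eps\sin s\cos\xi+\frac{n_2}{2n_1}\eps^2\cos2s\cos2\xi+O(\eps^3)\Big).
\end{equation}
Let $y$ be the mass coordinate, $\d y=\rho\,\d x-m\,\d t$. In the variables $(t,y)$, the Euler equations say that $w_\pm$ is constant along $\d y=\pm n^{-2}\d t$. Therefore, \eqref{k} gives a solution whenever $(\alpha,\beta)\mapsto(t,y)$ is a diffeomorphism satisfying
\begin{equation}\label{char}
t_\beta=n^2y_\beta,\qquad t_\alpha=-n^2y_\alpha .
\end{equation}
Equivalently, $t_s=n^2y_\xi$ and $t_\xi=n^2y_s$. In terms of $\Psi=ny$, the compatibility condition $(n^2y_\beta)_\alpha+(n^2y_\alpha)_\beta=0$ reads
\begin{equation}\label{KG}
\Psi_{ss}-\Psi_{\xi\xi}=Q\Psi,\qquad
Q=\frac{4n_{\alpha\beta}}{n}=\frac{4\N''}{\N}k'(\alpha)k'(\beta)=4n_2\eps^2\cos\alpha\cos\beta+O(\eps^3).
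\end{equation}
The shocks will lie close to $\xi=\pm\ell_0(s)$, where
\begin{equation}\label{l0}
\ell_0=\frac\pi2\Big(1-\frac{n_2\eps^2}{2}\Big).
\end{equation}

\begin{lemma}\label{L1}
There is a diffeomorphism $(s,\xi)\mapsto(t,x)$ onto its image, with $t$ even and $x,y$ odd in $\xi$, for which \eqref{k} solves the Euler equations and
\begin{equation}\label{coord}
\begin{aligned}
&t_s=E(1+O(\eps)),\qquad t_\xi=E\,O(\eps),\qquad t=(1+o(1))E/\nu,\\
&y=a^{2N}E\,(\xi+O(\eps)),\qquad x=aE\,(\xi/\rho_1+O(\eps)).
\end{aligned}
\end{equation}
Moreover, for some constant $c_0$,
\begin{equation}\label{y0}
y(s,\ell_0(s))=y_0(s)(1+O(\eps^3)),\qquad y_0:=a^{2N}E\Big(\frac\pi2+c_0\eps^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Solve \eqref{KG} in the $\xi$-direction with $\Psi=0$ and $\Psi_\xi=a^NE$ on $\xi=0$. Put
$$
\Psi_2=\frac{n_2}{4}(\sin2\xi-2\xi)\cos2s+b(\xi),\qquad b''=-2n_2\xi\cos2\xi,\quad b(0)=b'(0)=0.
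$$
Then $(\partial_s^2-\partial_\xi^2)\Psi_2=2n_2\xi(\cos2s+\cos2\xi)=4n_2\xi\cos\alpha\cos\beta$. Thus $a^NE(\xi+\eps^2\Psi_2)$ has the same Cauchy data as $\Psi$, and solves \eqref{KG} up to $a^NE\,O(\eps^3)$. By d'Alembert's formula and the Gr\"onwall inequality,
$$
\Psi=a^NE\big(\xi+\eps^2\Psi_2+O(\eps^3)\big).
$$
Define $y=\Psi/n$ and $t=\int_{-\infty}^sn^2y_\xi\,\d s'$, so that \eqref{char} holds. The estimates for $t$ and $y$ follow from \eqref{K} and \eqref{int}. They show that $t$ increases with $s$ and that $y$ increases along the level curves of $t$. Hence $(t,y)$ are coordinates. Define $x$ by the closed form $\d x=\rho^{-1}\d y+u\,\d t$, with $x=0$ on $\xi=0$. This gives the rest of \eqref{coord}.

On $\xi=\ell_0$ we have $\cos\xi=O(\eps^2)$. Hence, for some constant $c_0$,
$$
\frac1n=a^N\Big(1+\frac{n_2}{2}\eps^2\cos2s+O(\eps^3)\Big),\qquad
\Psi=a^NE\Big(\frac\pi2-\frac{\pi n_2}{4}\eps^2\cos2s+c_0\eps^2+O(\eps^3)\Big).
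$$
The terms in $\cos2s$ cancel in the product, which proves \eqref{y0}.
\end{proof}

\subsection{The Shocks}
In this subsection, a prime denotes the derivative in $s$ along the shock.

\begin{lemma}\label{L2}
There are a curve $\xi=\ell(s)=\ell_0(s)+O(\eps^3)$ and smooth states $(\rho^0,u^0)(s)$ for which this curve is a Lax shock of the second family, with the standing wave on its left and $(\rho^0,u^0)$ on its right. Let $\sigma=\d y/\d t$ along the curve, and let $\kappa=\sigma n^2$. Then
\begin{equation}\label{kappa}
\kappa=\frac{\pi\nu}{2}+O(\eps^{5/2}),\qquad \kappa'=O(\eps^3).
\end{equation}
The density $\rho^0$ is comparable to $a^{2N-1}\eps^4$, and
\begin{equation}\label{up}
|u^0+\Gamma|+c(\rho^0)\le C\Gamma\eps^2,\qquad |(w^0_\pm)'+\Gamma'|\le C\Gamma\eps^3 .
\end{equation}
Here $\Gamma(s)=(1+o(1))\frac{2P_1a}{\pi\nu}$. It is constant in Case I, and $\Gamma'/\Gamma=\frac15\eps^{5/2}(1+o(1))$ in Case II.
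\end{lemma}

\begin{proof}
We divide the proof into two steps.

\smallskip
\textbf{1}. Define the momentum potential by $\d Y=u\,\d y-P\,\d t$, with $Y\to0$ as $s\to-\infty$. By \eqref{K}, there are constants $c_1,c_2,c_3$ such that
$$
-Y_s(s,0)=Pn\Psi_\xi=a^{2N+1}E\big(P_1+c_1\eps\sin s+\eps^2(c_2+c_3\cos2s)+O(\eps^3)\big).
$$
Also $Y_\xi=a^{2N+1}E\,O(\eps)$. Put $Y_0(s)=\int_{-\infty}^sa^{2N+1}E(P_1+c_2\eps^2)\,\d s'$. Integrating the oscillating terms by parts and using \eqref{int}, we obtain $-Y=Y_0+Y_0'\,O(\eps)$. Therefore,
$$
-Y(s,\xi)=Y_0(\tilde s)\qquad\text{with}\quad \tilde s(s,\xi)=s+O(\eps).
$$
We define the shock by the equation
$$
y(s,\xi)=y_0(\tilde s(s,\xi)).
$$
Its right-hand side is $y_0(s)(1+O(\eps^3))$. By \eqref{coord}--\eqref{y0} and the implicit function theorem, it has a solution $\ell=\ell_0+O(\eps^3)$. Along this curve, $\sigma=y_0'(s)E^{-1}(1+O(\eps))$. This gives \eqref{kappa} and $\sigma'/\sigma=O(\eps)$. Moreover,
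\begin{equation}\label{ram}
\frac P\sigma-u=-\frac{\d Y}{\d y}=\Gamma(\tilde s),\qquad \Gamma:=\frac{Y_0'}{y_0'}.
\end{equation}
In Case I, $\Gamma$ is constant. In Case II, it is $|s|^{-1/5}$ times a rational function of $|s|^{-1/5}$ that is finite and positive at zero. The stated properties of $\Gamma$ follow.

\smallskip
\textbf{2}. With $P^0=P(\rho^0)$, the Rankine-Hugoniot conditions are
\begin{equation}\label{RH}
P-P^0=\sigma^2\Big(\frac1{\rho^0}-\frac1\rho\Big),\qquad u^0=u-\frac{P-P^0}{\sigma}.
\end{equation}
By \eqref{P}, the pressure is a strictly convex function of $1/\rho$ that decreases to zero. Since $0<\sigma<\rho c$, the first equation has a unique solution $\rho^0<\rho$. This solution is smooth and satisfies the Lax inequality $\rho^0c(\rho^0)<\sigma$.

The same equation shows that $\rho^0$ is comparable to $\sigma^2/P$, and hence to $a^{2N-1}\eps^4$. Thus $c(\rho^0)\le Ca\le C\Gamma\eps^2$ and $P^0+\rho^0c(\rho^0)^2\le C\eps^4P$. Logarithmic differentiation of the equation gives $|(\log\rho^0)'|\le C\eps$, so that $|K(\rho^0)'|\le C\Gamma\eps^3$. Finally, $u^0=-\Gamma(\tilde s)+P^0/\sigma$ by \eqref{ram}. The last term and its derivative are bounded by $C\Gamma\eps^4$. This proves \eqref{up}.
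\end{proof}

We write this shock as $x=\bar X(t)$. By \eqref{coord}, $\bar X$ is comparable to $a\nu t$. Also $\d\bar X/\d t=u+\kappa c=a\,O(\eps)$.

\subsection{The Incoming Flow}

\begin{lemma}\label{L3}
The Euler equations have a smooth bounded solution $\bar w^0$, with positive density, in a punctured neighborhood of the origin in $\{t\ge0,\,x\ge0\}$, which equals $(\rho^0,u^0)$ on the shock. With $r=t+x$, it satisfies
\begin{equation}\label{temp}
r^j\,|\nabla^j_{t,x}(\bar w^0_\pm,\log\rho)|\le C_j|\log r|^{C_j}\qquad\text{for all } j\ge0.
\end{equation}
In Case I, its density is bounded below. In Case II, there is $\Gamma_0>0$ such that, at $t=0$ and as $x\to0+$,
\begin{equation}\label{data}
u\sim-\frac{\Gamma_0}{|\log x|},\qquad \partial_x\bar w^0_\pm\sim-\frac{\Gamma_0}{x\log^2x},\qquad K\le C|\log x|^{-5}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a small time $t_1$, and let $\Gamma_1$ be the value of $\Gamma$ on the shock at that time. Measure times in units of $t_1$, velocities in units of $\Gamma_1$, and lengths in units of $\Gamma_1t_1$. For $\frac12\le t\le2$, the shock is then $C^1$-close to $x=0$. On it, \eqref{up} gives $u=-1+o(1)$ and $c=o(1)$. Along the shock, $\d w_\pm/\d t=(\d\bar X/\d t-\lambda_\pm)\partial_xw_\pm$ and $\d t/\d s=(1+o(1))\nu t$. Hence
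\begin{equation}\label{grad}
\Big|t\,\partial_xw_\pm+(1+o(1))\frac{\Gamma'}{\nu\Gamma}\Big|\le C\eps
\end{equation}
there. In particular, $|\partial_xw_\pm|\le C\eps^{1/2}$.

We solve the Euler equations from this arc, with the distance in $x$ from the shock as the evolution variable. We have
$$
(\partial_t+\lambda_\pm\partial_x)\partial_xw_\pm=-\partial_x\lambda_\pm\,\partial_xw_\pm,\qquad
(\partial_t+u\partial_x)\log\rho=-\partial_xu.
$$
By \eqref{P}, $\d c/\d K=\rho c'/c$ is bounded, so that $|\partial_x\lambda_\pm|\le C(|\partial_xw_+|+|\partial_xw_-|)$. By a continuity argument, for $|x|\le2$, the quantities $\partial_xw_\pm$ and $\rho$ change only by factors $1+o(1)$ along the corresponding curves, and $\lambda_\pm=-1+o(1)$. Hence the smooth solution exists on $\{|t+x-1|\le\frac14,\ |x|\le2\}$. By uniqueness, the pieces obtained for different $t_1$ fit together. They cover the required neighborhood.

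In Case I, the construction is invariant under $(t,x)\mapsto e^{2\pi\nu}(t,x)$, which gives all the claims. In Case II, $\eps$ is comparable to $|\log t_1|^{-2}$. By \eqref{RH}, each derivative of the rescaled data $(w^0_\pm,\log\rho^0)$, and of the rescaled shock, is bounded by a power of $1/\eps$. The derivatives of any order $j\ge2$ solve linear transport equations. Their coefficients are controlled by $\partial_xw_\pm$, and their sources are polynomials in derivatives that have already been estimated. Induction gives \eqref{temp}. Finally, $\Gamma\sim\Gamma_0/|\log t_1|$ and $\Gamma'/(\nu\Gamma)\sim1/|\log t_1|\gg\eps$. Thus \eqref{data} follows from \eqref{up} and \eqref{grad}.
\end{proof}

The \emph{background solution} $\bar U$ is the standing wave for $|x|<\bar X(t)$, the flow of Lemma \ref{L3} for $x>\bar X(t)$, and its image under $(x,u)\mapsto(-x,-u)$ for $x<-\bar X(t)$.

We let $U_0=\bar U(0,\cdot)$ near $x=0$, and extend it smoothly, with positive density, so that it equals $(\rho_\infty,0)$ for large $|x|$. By Lemma \ref{L3}, $U_0$ has the properties listed in Theorem \ref{T2}.

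\section{Linear Instability}\label{S4}
From now on, the constants implicit in $\prec$ may depend on the fixed $\eps$ of Case I. Constants denoted by $C$ or $O(\cdot)$ in \S\ref{S42}--\S\ref{S43} remain uniform in $\eps$. For terms containing the unknowns, $O(\cdot)$ refers only to the supremum norm.

\subsection{The Free Boundary Problem}
We keep the incoming flows fixed, and perturb the shocks and the flow between them. Put
\begin{equation}\label{V}
\begin{aligned}
&X_\pm=\pm\bar X+t\,d_\pm(\tau),\qquad x(t,z)=\tfrac{1+z}2X_++\tfrac{1-z}2X_-\quad\text{for } |z|\le1,\\
&w_\pm(t,x(t,z))=\bar w_\pm(t,z\bar X(t))+v_\pm(\tau,z).
\end{aligned}
\end{equation}
The unknown is $V=(v_+,v_-,d_+,d_-)$, with the norms
$$
\|V\|_0=\|v\|_{L^\infty}+|d|,\qquad \|V\|_1=\|V\|_0+\|\partial_zv\|_{L^\infty}.
$$

Let $J=(J_1,J_2)$ be the inner state minus the outer state at a shock $X$. Then $J=J_1(1,X')$, where $X'=\d X/\d t$. On the right shock, the Rankine-Hugoniot conditions determine $w_-$ and $X'$ in terms of $w_+$ and the outer state. Indeed, their Jacobian with respect to $(w_-,X')$ has modulus $\frac{\rho}{2c}J_1(\lambda_--X')^2\neq0$. The left shock is symmetric. Thus the problem takes the form
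\begin{equation}\label{FB}
\partial_\tau v_\pm+\Lambda_\pm\partial_zv_\pm=f_\pm,\qquad
v_\mp|_{z=\pm1}=g_\pm,\qquad \partial_\tau d_\pm=h_\pm,
\end{equation}
where $\Lambda_\pm=t(\lambda_\pm-\partial_tx)/\partial_zx$ and $\pm\Lambda_\pm>0$. The functions $g_\pm,h_\pm$ depend on $(\tau,v_\pm(\tau,\pm1),d_\pm)$. The functions $\Lambda_\pm,f_\pm$ depend on $(\tau,z,v_+,v_-)$ and on the four numbers $v_\pm(\tau,\pm1),d_\pm$. All of $f_\pm,g_\pm,h_\pm$ vanish at $V=0$.

By \S\ref{S3}, these functions are defined for $\tau\le\tau_*$ and $\|V\|_0\le|\tau|^{-C}$, for suitable $\tau_*$ and $C$. They and each of their derivatives are $\prec1$, and so is $1/\Lambda_\pm$. The density stays positive and the Lax inequalities hold in this range.

Solutions in $L^\infty$ of the linearization of \eqref{FB} at $V=0$ are defined by integration along characteristics. The aim of this section is the following result.

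\begin{proposition}\label{Plin}
The linearized problem has the following properties.
\begin{itemize}
\item[\rm(i)] It has a $C^1$ solution $\Phi$ on $(-\infty,\tau_*]$ with
$$
\|\Phi(\tau)\|_1\prec e^{\tau/5},\qquad e^{3\tau/10}\prec\|\Phi(\tau)\|_0 .
$$
\item[\rm(ii)] Let $V$ solve it on $[\tau_0,\tau_1]$, with source terms $\prec e^{\tau/3}$ in each of the three equations, and let $\|V(\tau_0)\|_0\prec e^{\tau_0/3}$. Then $\|V(\tau)\|_0\prec e^{\tau/3}$, with constants independent of $\tau_0$ and $\tau_1$.
\end{itemize}
\end{proposition}

\subsection{Reduction to a Wave Equation}\label{S42}
We omit the bars on the background solution. A solution $V$ of the linearized problem corresponds to the Eulerian variations
$$
\dot X_\pm=td_\pm,\qquad \dot w_\pm=v_\pm-\big(\tfrac{1+z}2\dot X_++\tfrac{1-z}2\dot X_-\big)\partial_xw_\pm .
$$
In these variables, the linearized equations and Rankine-Hugoniot conditions are
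\begin{equation}\label{lin}
\partial_t\dot U+\partial_x(\nabla F\,\dot U)=0,\qquad
\frac{\d}{\d t}(J\dot X_\pm)=(\nabla F-X_\pm')\dot U\quad\text{on } x=X_\pm.
\end{equation}
For the second equation, one uses that the states on both sides of the shock solve the Euler equations. Together, they say that the measure
$$
\mathfrak m=\dot U\,\mathbf 1_{(X_-,X_+)}+\sum_\pm\pm J\dot X_\pm\,\delta_{X_\pm}
$$
is conserved, with flux $\nabla F\,\dot U\,\mathbf 1_{(X_-,X_+)}+\sum_\pm\pm X'_\pm J\dot X_\pm\delta_{X_\pm}$. The first component of this flux is $\mathfrak m_2$. Hence
$$
I_1=\int\mathfrak m_1,\qquad I_2=\int\mathfrak m_2,\qquad I_3=\int(x\,\mathfrak m_1-t\,\mathfrak m_2)
$$
are constant in time. We call a state or a solution \emph{balanced} if $I_1=I_2=I_3=0$.

For a balanced solution, let $Z(t,x)=\mathfrak m(t)((-\infty,x])$ for $X_-<x<X_+$. Then $Z_x=\dot U$ and $Z_t+\nabla F\,Z_x=0$. On the shocks, $Z=-J\dot X_\pm$, so that $Z_2=X'_\pm Z_1$. Also $\int Z_1\,\d x=0$. Conversely, every such $Z$ gives a balanced solution. Put
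$$
A=-Z_1/\rho,\qquad G=Z_2-uZ_1.
$$
The equations for $Z$ become $\rho(A_t+uA_x)=G_x$ and $G_t+uG_x=\rho c^2A_x$. In the characteristic coordinates, these are
$$
A_\beta=n^2G_\beta,\qquad A_\alpha=-n^2G_\alpha ,
$$
which is again system \eqref{char}. On $\xi=\pm\ell$, we have $G=\mp\sigma A$.

Set $\psi=nG$, $\chi=A/n$, $p_+=\psi_\alpha$, and $p_-=\psi_\beta$. Then $\psi$ solves \eqref{KG}, and
\begin{align}
&(\partial_s\pm\partial_\xi)p_\pm=\tfrac12Q\psi,\qquad \psi=\mp\kappa\chi\quad\text{on }\xi=\pm\ell,\label{w1}\\
&\chi_s=\psi_\xi-\frac{n_\xi}{n}\psi-\frac{n_s}{n}\chi,\qquad
\chi_\xi=\psi_s-\frac{n_s}{n}\psi-\frac{n_\xi}{n}\chi,\label{w2}
\end{align}
where $n_s/n$ and $n_\xi/n$ are $O(\eps)$. The form $Z_1\d x-Z_2\d t=-(A\,\d y+G\,\d t)$ is closed and vanishes along the shocks. Therefore, by \eqref{coord}, the condition $\int Z_1\,\d x=0$ reads, on any slice $s={\rm const.}$,
\begin{equation}\label{w3}
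\int_{-\ell}^{\ell}\big((1+O(\eps))\chi+O(\eps)\psi\big)\d\xi=0.
\end{equation}
Differentiating the boundary condition and using \eqref{kappa}, we obtain
\begin{equation}\label{w4}
p_\mp=-Rp_\pm+O(\eps^3)\psi+O(\eps^3)\chi\quad\text{on }\xi=\pm\ell,
\end{equation}
where
$$
R=\frac{(1-\kappa)(1-\ell')}{(1+\kappa)(1+\ell')}=1-\pi\nu+O(\eps^{5/2}).
$$

We record two consequences. First, the supremum of $|p_+|+|p_-|+|\psi|+|\chi|$ grows at most by a constant factor over $s$-intervals of bounded length. This also holds if we start or end on a level curve of $t$, since its slope $\d s/\d\xi$ is $O(\eps)$. Second, on a level curve of $t$, this supremum and $t\|V\|_0$ are comparable up to factors $\prec1$.

\subsection{Parametric Resonance}\label{S43}
On a slice $s\in2\pi\mathbb Z$, we unfold $(p_+,p_-)$ to a function $f$ on $\mathbb T=\R/2\pi\mathbb Z$:
$$
f(\omega)=p_+(s,\xi),\qquad f(\pi-\omega)=-p_-(s,\xi),\qquad \omega=\frac{\pi\xi}{2\ell(s)}\in\Big(-\frac\pi2,\frac\pi2\Big).
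$$
Given $f$, the relation $\psi_\xi=p_--p_+$ and the second equation in \eqref{w2} determine $(\psi,\chi)$ on the slice up to two constants. These constants are fixed by \eqref{w3} and by the sum of the two boundary conditions. We obtain $|\psi|+|\chi|\le C\|f\|_\infty$.

Since $\int_{\mathbb T}f=-\frac{\pi}{2\ell}(\psi(\ell)-\psi(-\ell))$, the difference of the boundary conditions says that the mean $\langle f\rangle$ equals a linear functional of $f$ of norm $O(\eps^2)$. Hence the balanced states correspond bijectively to the functions $f-\langle f\rangle\in L^\infty(\mathbb T)$ of mean zero. Write
$$
f-\langle f\rangle=b_+(\cos\omega+\sin\omega)+b_-(\cos\omega-\sin\omega)+f^\perp,
$$
where $f^\perp$ has no Fourier modes $0,\pm1$. Define
$$
S=\max\{|b_-|,\ \eps^{1/4}\|f^\perp\|_\infty\},\qquad M=\max\{|b_+|,\,S\}.
$$

\begin{lemma}\label{Lres}
Let a hat denote the values on the next slice $s+2\pi$. For every balanced solution,
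$$
\Big|\hat b_+-\Big(1+\frac{5\pi\nu}{2}\Big)b_+\Big|\le C\eps^{9/4}M,\qquad \hat S\le S+C\eps^{9/4}M.
$$
\end{lemma}

\begin{proof}
We measure $s$ from the first slice and freeze $\eps,\nu$ there. The proof has three steps.

\smallskip
\textbf{1}. Follow the characteristics through their reflections, and let $\Theta(\omega)$ be the starting point of the one that ends at $\omega$. By \eqref{l0}, a round trip takes the time $2\pi-\pi n_2\eps^2+O(\eps^3)$. Also $\ell'=O(\eps^3)$. Hence $\Theta$ is a bi-Lipschitz map of $\mathbb T$ with
$$
\Theta(\omega)=\omega-\pi n_2\eps^2+O(\eps^3),\qquad \Theta'=1+O(\eps^3).
$$
There are at most three reflections, and exactly two for $\omega$ outside a set of measure $O(\eps^2)$. Let $r(\omega)$ be $1-\pi\nu$ raised to the number of reflections.

\smallskip
\textbf{2}. Let $H$ be a periodic primitive of $f-\langle f\rangle$. By \eqref{w1} and \eqref{w4}, $p_\pm$ differ from the freely transported data by $O(\eps^2)\|f\|_\infty$. On the boundary, $\psi=O(\eps^2)\|f\|_\infty$. Integration in $\xi$ gives
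$$
\psi(s,\xi)=H(\pi-\xi-s)-H(\xi-s)+O(\eps^2)\|f\|_\infty .
$$
Up to $O(\eps^2)$, the characteristic ending at $\omega$ has the unfolded position $\omega+s$. Thus, modulo $2\pi$, $\xi=\omega+s$ when it moves to the right, and $\xi=\pi-\omega-s$ when it moves to the left. In both cases, the source term for the unfolded function is
$$
\pm\tfrac12Q\psi=2n_2\eps^2\cos\omega\,\cos(\omega+2s)\big(H(\pi-\omega-2s)-H(\omega)\big)+O(\eps^3)\|f\|_\infty .
$$
We integrate over $0\le s\le2\pi$, and use $-\int_{\mathbb T}H\cos=\int_{\mathbb T}f\sin$. This yields
\begin{equation}\label{period}
\hat f(\omega)=r(\omega)f(\Theta(\omega))+2n_2\eps^2\cos\omega\int_{\mathbb T}f(\omega')\sin\omega'\,\d\omega'+O(\eps^{5/2})\|f\|_\infty .
\end{equation}

\smallskip
\textbf{3}. Let $f_c,f_s$ be the coefficients of $\cos\omega,\sin\omega$ in $f$. By Step 1 and a change of variables, the Fourier modes $0,\pm1$ of $r\,f^\perp\circ\Theta$ are $O(\eps^3)\|f^\perp\|_\infty$. The shift by $\pi n_2\eps^2$ adds $\pi n_2\eps^2(-f_s,f_c)$ to $(f_c,f_s)$. The integral term in \eqref{period} adds $2\pi n_2\eps^2(f_s,0)$. Therefore,
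$$
(\hat f_c,\hat f_s)=(1-2\pi\nu)(f_c,f_s)+\pi n_2\eps^2(f_s,f_c)+O(\eps^{5/2})\|f\|_\infty .
$$
By \eqref{nu}, $n_2\eps^2=\frac92\nu$, so that
$$
\hat b_\pm=\big(1-2\pi\nu\pm\tfrac92\pi\nu\big)b_\pm+O(\eps^{5/2})\|f\|_\infty .
$$
Since $0<r\le1$, formula \eqref{period} also gives
$$
\|\hat f^\perp\|_\infty\le\|f^\perp\|_\infty+C\eps^2(|b_+|+|b_-|)+C\eps^{5/2}\|f\|_\infty .
$$
The lemma follows, because $\|f\|_\infty\le C\eps^{-1/4}M$ and $\hat\eps/\eps=1+O(\eps^{5/2})$.
\end{proof}

\subsection{Proof of Proposition \ref{Plin}}
We divide the proof into four steps.

\smallskip
\textbf{1}. \emph{Upper bound for balanced solutions.} Over one period, $E$ is multiplied by $1+2\pi\nu(1+o(1))$. Since $\frac65<\frac54<\frac{13}{10}$, Lemma \ref{Lres} gives $\hat M\le(\hat E/E)^{13/10}M$. We iterate and use the two observations at the end of \S\ref{S42}. For balanced solutions, we obtain
\begin{equation}\label{growth}
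\|V(\tau)\|_0\le C|\tau'|^Ce^{3(\tau-\tau')/10}\|V(\tau')\|_0\qquad\text{for }\tau'\le\tau\le\tau_*.
\end{equation}

\textbf{2}. \emph{The growing solution.} By Lemma \ref{Lres}, the cone $\{S\le b_+\}$ is invariant, and $\hat b_+\ge(\hat E/E)^{6/5}b_+$ in it. Start on the slice $s_*-2\pi j$ with $S=0$, and normalize so that $b_+(s_*)=1$. Then $M\le CE^{6/5}$ on all intermediate slices, uniformly in $j$. By the Arzel\`a-Ascoli theorem, a subsequence converges to a Lipschitz solution $(\psi,\chi)$ on $\{s\le s_*\}$ with
$$
b_+(s_*)=1,\qquad |p_\pm|+|\psi|+|\chi|\prec t^{6/5}.
$$
The corresponding balanced solution $\Phi$ satisfies $\|\Phi\|_0\prec e^{\tau/5}$ and $\Phi(\tau_*)\ne0$. By \eqref{growth}, $e^{3\tau/10}\prec\|\Phi(\tau)\|_0$.

\smallskip
\textbf{3}. \emph{Its regularity.} Let $p(s)=p_+(s,\ell(s))$. Following a characteristic backward through one round trip, we obtain from \eqref{w1} and \eqref{w4} that
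$$
p(s)=R_2(s)\,p(\vartheta(s))+p_0(s).
$$
Here $\vartheta=s-2\pi+O(\eps^2)$ and $R_2=1-2\pi\nu+O(\eps^{5/2})$ are smooth with bounded derivatives, and $\vartheta'=1+O(\eps^3)$. In particular, $0<R_2<1$ and $R_2\vartheta'<1$. The term $p_0$ consists of integrals of $Q\psi$ along the two segments, and of smooth multiples of boundary values of $\psi$ and $\chi$. Iteration gives
$$
p=\sum_{j\ge0}\Big(\prod_{i<j}R_2\circ\vartheta^i\Big)\,p_0\circ\vartheta^j .
$$
The function $p_0$ is continuous and $\prec t^{6/5}$, so $p$ is continuous. By transport from the right boundary, $p_\pm$ are continuous. Hence $\psi,\chi\in C^1$, and $p_0\in C^1$ with $p_0'\prec t^{6/5}$. The derivative of the $j$-th term is bounded by $(|p_0'|+Cj|p_0|)\circ\vartheta^j$. The number of round trips per unit of $\tau$ is $\prec1$. Thus the series converges in $C^1$, and $p'\prec t^{6/5}$. It follows that $\psi,\chi\in C^2$, with second derivatives $\prec t^{6/5}$. This proves (i).

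\smallskip
\textbf{4}. \emph{Source terms.} Divide $[\tau_0,\tau_1]$ by points $\tau^{(j)}$ into steps of length $|\tau^{(j)}|^{-C}$, with $C$ large. On one step, a characteristic is reflected at most once, and the Volterra iteration along characteristics converges. Hence the solution is bounded there by its starting value and the sources, up to a factor $\prec1$.

The functionals $I_1/t$, $I_2/t$, and $I_3/t^2$ of $V$ have norms $\prec1$, and the $I_k$ are conserved in the absence of sources. Summing over the steps, we obtain $I_1,I_2\prec t^{4/3}$ and $I_3\prec t^{7/3}$. Let $V^\sharp(\tau)$ be the state with the same values of $I_k$ for which $\dot X_\pm=0$, $\dot m$ is constant, and $\dot\rho$ is affine in $x$. Then $\|V^\sharp\|_0\prec e^{\tau/3}$, and $V-V^\sharp$ is balanced.

At the end of each step, $V-V^\sharp$ differs from the homogeneous evolution of its previous value by a balanced state of norm $\prec e^{\tau^{(j)}/3}$. By \eqref{growth},
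$$
\|(V-V^\sharp)(\tau)\|_0\le C\sum_{\tau^{(j)}\le\tau}|\tau^{(j)}|^C\,e^{\tau^{(j)}/3}\,e^{3(\tau-\tau^{(j)})/10}\prec e^{\tau/3},
$$
since $\frac13>\frac3{10}$. This proves (ii). \qed

\section{Uniform Estimates for the Forced Problem}\label{S5}
In this section, $B$ is a smooth deterministic function with
\begin{equation}\label{B}
\|B(t)\|_{C^2_b}\le t^{1/3}.
\end{equation}
No constant, and in particular not the small time $T$, will depend on $B$.

\subsection{The Forced Incoming Flow}

\begin{lemma}\label{Lout}
For small $T$, system \eqref{path} with datum $U_0|_{x>0}$ has a smooth solution $\tilde w^0$ on the set $\{0\le t\le T,\ x\ge0\}\setminus\{(0,0)\}$. Outside any neighborhood of the origin, it is bounded in $C^1$ and its density is bounded below. Near the origin, with $r=t+x$,
$$
|\tilde w^0-\bar w^0|+r\,|\nabla_{t,x}(\tilde w^0-\bar w^0)|\le Cr^{1/3}|\log r|^C.
$$
The same holds for $x\le0$.
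\end{lemma}

\begin{proof}
Use the units from the proof of Lemma \ref{L3}, and consider the trapezoid
$$
\{0\le t\le\tfrac32,\ |t+x-1|\le\tfrac14-\tfrac t8\}.
$$
Both characteristic speeds are close to $-1$, so this is a domain of determinacy. In these units, the $C^2_x$ norm of $B$ is at most $\delta=Ct_1^{1/3}|\log t_1|^C$.

The difference $\tilde w^0-\bar w^0$ solves transport equations with zero data, coefficients controlled by $\partial_x\bar w^0=o(1)$, and sources $O(\delta)$. Hence it is $O(\delta)$. In the equations for its $x$-derivative, the second derivatives of $\bar w^0$ occur only multiplied by $B$ or by the difference itself. By \eqref{temp} and the Gr\"onwall inequality, this derivative is at most $C\delta|\log t_1|^C$. The time derivative is then bounded by the equation. These estimates close for small $t_1$. By \eqref{temp}, they also keep the density positive.

The pieces fit together by uniqueness. Away from the origin, we use the usual local theory, whose $C^1$ estimates involve only \eqref{B}.
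\end{proof}

We now use these incoming flows, and define $V$ by \eqref{V} with $\tilde w_\pm$ in place of $w_\pm$. By Galilean invariance, the Rankine-Hugoniot conditions keep their form in terms of $\tilde w_\pm$ and $X_\pm'-B(t,X_\pm)$. Thus $V$ again solves a problem of the form \eqref{FB}.

By \eqref{B} and Lemma \ref{Lout}, the new functions $\Lambda_\pm,f_\pm,g_\pm,h_\pm$ differ from the old ones by terms $\prec e^{\tau/3}$. The same bound holds for their first derivatives in $z$ and in the unknowns, and for $\partial_\tau g_\pm$. No time derivative of $B$ occurs in these quantities.

\subsection{Estimate of the Derivatives}
The next lemma shows that the derivatives of $V$ are controlled by $V$ itself. Hence no new shock forms in the layer. The weights in the proof are a linearized form of those of Lax \cite{Lax64}.

\begin{lemma}\label{Lder}
Let $V$ be a $C^1$ solution of the forced problem on $[\tau_0,\tau_1]$, with
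$$
\|V\|_1\le e^{\tau/6},\qquad \|V\|_0\prec e^{\tau/5},\qquad \|V(\tau_0)\|_1\prec e^{\tau_0/5}.
$$
Then $\|V\|_1\prec e^{\tau/5}$, with constants independent of $\tau_0$ and $\tau_1$.
\end{lemma}

\begin{proof}
In Steps 1--2 we study the linearized problem, so that all coefficients refer to $\bar U$.

\smallskip
\textbf{1}. Let $D_\pm=\partial_t+\lambda_\pm\partial_x$. Up to terms in $\partial_x\dot w_-$ and undifferentiated terms,
$$
D_+\partial_x\dot w_++\Big(\partial_x\lambda_++\frac{\partial\lambda_+}{\partial w_+}\partial_xw_+\Big)\partial_x\dot w_+=0 .
$$
Since $D_+\alpha=0$ and $\alpha_x=-1/(2ct_\alpha)$, we have $D_+\log(ct_\alpha)=\partial_x\lambda_+$. By \eqref{char}, $(t_\alpha/n)_\beta=n_\alpha t_\beta/n^2$. Also $\partial\lambda_+/\partial w_+=-c\N'/\N$ and $\partial_xw_+=-k'(\alpha)/(ct_\alpha)$. Hence
$$
D_+\log\frac{t_\alpha}{n}=\frac{n_\alpha}{nt_\alpha}=\frac{\partial\lambda_+}{\partial w_+}\partial_xw_+ .
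$$
The other family is symmetric. Therefore, with
$$
\varpi_+=ct_\alpha^2/n,\qquad \varpi_-=ct_\beta^2/n,
$$
the equation for $\varpi_\pm\partial_x\dot w_\pm$ has no diagonal term.

\smallskip
\textbf{2}. We have $\dot U=\frac{\rho}{2c}\big(\dot w_+(1,\lambda_+)-\dot w_-(1,\lambda_-)\big)$. Apply the covector $(-X_+',1)$ to the second equation in \eqref{lin}. Up to a multiple of $\dot X_+$, this gives
$$
(1-\kappa)^2\dot w_+=(1+\kappa)^2\dot w_-\qquad\text{on the right shock},
$$
because $\lambda_\pm-X_+'=\pm c(1\mp\kappa)$. We differentiate along the shock. Up to undifferentiated terms, we find $(1-\kappa)^3\partial_x\dot w_+=-(1+\kappa)^3\partial_x\dot w_-$. On the other hand, \eqref{char} and $\d y=\sigma\,\d t$ give
$$
\frac{t_\beta}{t_\alpha}=\frac{(1+\kappa)(1-\ell')}{(1-\kappa)(1+\ell')}.
$$
Thus the reflection coefficient for the weighted derivatives has modulus
\begin{equation}\label{refl}
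\frac{1-\kappa}{1+\kappa}\Big(\frac{1-\ell'}{1+\ell'}\Big)^2=1-\pi\nu+O(\eps^{5/2})<1.
\end{equation}
The same holds on the left shock.

\smallskip
\textbf{3}. We return to the nonlinear problem. Put $e_\pm=\varpi_\pm\partial_zv_\pm/(t\bar X)$. The weights $\varpi_\pm/(t\bar X)$, their inverses, and their derivatives are $\prec1$. Let $\mathcal D_\pm=\partial_\tau+\Lambda_\pm\partial_z$ be the derivative along the actual characteristics. For $C^1$ solutions, the differentiated equations hold in integral form along these curves. The nonlinear and forcing terms in them are $\prec\|V\|_1^2+e^{\tau/3}\prec e^{\tau/3}$. By Step 1,
$$
\mathcal D_\pm e_\pm+e_\pm-\mathsf a_\pm\partial_zv_\mp\prec e^{\tau/5},
$$
where $\mathsf a_\pm(\tau,z)$ and their derivatives are $\prec1$.

By \eqref{FB}, $\mathcal D_\pm v_\mp=(\Lambda_\pm-\Lambda_\mp)\partial_zv_\mp+f_\mp$. Let $\bar\Lambda_\pm$ be the background speeds. Then
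$$
\tilde e_\pm=e_\pm-\frac{\mathsf a_\pm v_\mp}{\bar\Lambda_\pm-\bar\Lambda_\mp}
\qquad\text{satisfies}\qquad \mathcal D_\pm\tilde e_\pm+\tilde e_\pm\prec e^{\tau/5}.
$$
By differentiating the boundary condition in \eqref{FB} and using \eqref{refl}, we obtain
$$
|\tilde e_\mp|\le|\tilde e_\pm|+C|\tau|^Ce^{\tau/5}\qquad\text{at } z=\pm1.
$$
Now follow a characteristic backward through its reflections to the time $\tau_0$. The number of reflections per unit of $\tau$ is $\prec1$. Summing the contributions gives $\tilde e_\pm\prec e^{\tau/5}$.
\end{proof}

\subsection{Approximate Solutions}
We use the classical theory of hyperbolic free boundary problems in Li-Yu \cite{LY}, in the following form. Data of class $C^1$ for \eqref{FB} that satisfy the compatibility conditions of orders zero and one give a unique local $C^1$ solution. It continues as long as $\|V\|_1$ stays bounded and $V$ stays in a compact part of the range in which \eqref{FB} is defined.

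\begin{proposition}\label{Papp}
There is $T>0$ with the following property. For every smooth $B$ satisfying \eqref{B}, every $\mu\in[-1,1]$, and every $\tau_0<\log T$, the forced problem has a $C^1$ solution on $[\tau_0,\log T]$ with
\begin{equation}\label{main}
\|V(\tau)-\mu\Phi(\tau)\|_0\prec e^{\tau/3},\qquad \|V(\tau)\|_1\prec e^{\tau/5}.
\end{equation}
The constants are independent of $B$, $\mu$, and $\tau_0$. The value $V(\tau)$ depends continuously on $B$, and only on its restriction to $t\le e^\tau$.
\end{proposition}

\begin{proof}
The state $\mu\Phi(\tau_0)$ satisfies the linearized compatibility conditions. Hence it satisfies the nonlinear ones up to errors $\prec\|\Phi(\tau_0)\|_1^2+e^{\tau_0/3}\prec e^{\tau_0/3}$. These conditions prescribe the value and the slope of $v_\mp$ at $z=\pm1$. We correct first the value and then the slope, using fixed cut-off functions. This gives compatible data with $\|V(\tau_0)-\mu\Phi(\tau_0)\|_1\prec e^{\tau_0/3}$.

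Suppose that $\|V\|_1\le e^{\tau/6}$ on $[\tau_0,\tau_1]$. Then $V-\mu\Phi$ solves the linearized problem with sources $\prec\|V\|_1^2+e^{\tau/3}\prec e^{\tau/3}$. Proposition \ref{Plin}(ii) gives the first bound in \eqref{main}, and hence $\|V\|_0\prec e^{\tau/5}$. Lemma \ref{Lder} gives the second bound. If $T$ is small, it follows that $\|V\|_1\le\frac12e^{\tau/6}$, and that $V$ stays inside the range in which \eqref{FB} is defined. Thus the solution continues up to $\log T$. The last assertion follows from uniqueness and the uniform bounds.
\end{proof}

\section{Martingale Solutions: Proof of Theorem \ref{T2}}\label{S6}
We divide the proof into three steps.

\smallskip
\textbf{1}. \emph{Passage to the limit.} The stopping time \eqref{stop} is almost surely positive, by the H\"older continuity of $B$. Put
$$
B^*(t)=B(t)\min\big\{1,\ t^{1/3}/\|B(t)\|_{C_b^2}\big\},
$$
so that $B^*=B$ on $[0,\st]$. Extend $B^*$ by zero to $t<0$, and mollify it in $x$ and over past times. This gives smooth adapted processes $B_j$ that satisfy \eqref{B} and converge to $B^*$ in $C([0,T];C^1_b)$.

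Apply Lemma \ref{Lout} and Proposition \ref{Papp} to $B_j$, with $\tau_0=-j$, and extend $V_j$ constantly to $\tau<-j$. The incoming flows and the functions $V_j$ satisfy deterministic Lipschitz bounds on compact subsets of their domains. Hence their joint laws with $(W_k)_k$ and $B$ are tight for locally uniform convergence. By the Skorokhod theorem, we may assume that a subsequence converges almost surely.

The derivatives converge weakly-$*$, and the coefficients converge uniformly. Thus \eqref{path}, \eqref{FB}, and \eqref{main} pass to the limit. We obtain a two-shock solution $U^\mu$ with force $B^*$ and datum $U_0$. It is bounded and continuous in $L^1_{\rm loc}$, and in Case I its density is bounded below.

For $t>e^{-j}$, the increments of $(W_k)_k$ after $t$ are independent of the noise and of the $j$-th approximation up to time $t$. This property is preserved under convergence in law. Therefore, the limits $W_k$ are Brownian motions for the augmented filtration generated by them and by $U^\mu$. Two values of $\mu$ can be treated jointly, with the same $B_j$, which places the two solutions on one basis. If $\zeta_k\equiv0$, the Arzel\`a-Ascoli theorem gives deterministic solutions.

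\smallskip
\textbf{2}. \emph{The entropy inequalities.} We first recall why Lax shocks dissipate every convex entropy \cite{Lax71}. Fix the outer state $U^0$ of the right shock, and parametrize the inner state $U$ and the speed $\mathsf s$ by $\rho\ge\rho^0$. By \eqref{RH} and the convexity of the pressure in $1/\rho$, the speed $\mathsf s=u^0+\sigma/\rho^0$ is increasing. Differentiating the Rankine-Hugoniot conditions, we obtain
$$
\frac{\d}{\d\rho}\Big(q(U)-q(U^0)-\mathsf s\big(\eta(U)-\eta(U^0)\big)\Big)
=\frac{\d\mathsf s}{\d\rho}\Big(\eta(U^0)-\eta(U)-\nabla\eta(U)(U^0-U)\Big)\ge0 .
$$
Hence $[q]-X_+'[\eta]\le0$, where $[\,\cdot\,]$ is the right value minus the left value. The left shock is symmetric.

First let $\varphi$ vanish near $t=0$. On its support, $(\rho,u-B)$ is Lipschitz in each of the three regions and $\rho$ is bounded below, with deterministic bounds. Extend each of the three pieces constantly in $x$ beyond the shocks, and apply the It\^o formula at fixed $x$. Inside the corresponding region and for $t\le\st$, \eqref{path} gives
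$$
\d\eta+\partial_xq\,\d t=\rho\,\partial_m\eta\sum_k\zeta_k\,\d W_k+\frac12\rho^2\partial_m^2\eta\sum_k\zeta_k^2\,\d t .
$$
Multiply by $\varphi$ and by cut-off functions of $(x-X_\pm(t))/\delta$ supported in that region. These are adapted and $C^1$ in $t$. Integrate, sum over the regions, and let $\delta\to0$. We obtain \eqref{EI} as an identity, with the additional nonpositive term
$$
\sum_\pm\int_0^\st\big([q]-X_\pm'[\eta]\big)\varphi(t,X_\pm)\,\d t
$$
on the right-hand side. General $\varphi$ are reached by a cut-off in time, since all integrands in \eqref{EI} are bounded and $U^\mu(t)\to U_0$ pointwise for $x\neq0$.

\smallskip
\textbf{3}. \emph{The solutions are different.} Let $\mu\ne\mu'$. By \eqref{main} and Proposition \ref{Plin}(i),
$$
\|V^\mu(\tau)-V^{\mu'}(\tau)\|_0\ge C^{-1}|\mu-\mu'|\,|\tau|^{-C}e^{3\tau/10}-C|\tau|^Ce^{\tau/3}>0
$$
for all sufficiently negative $\tau$. The function $V$ is determined by $U$ and $B$. Thus two such solutions with the same noise differ at all small positive times.

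It remains to compare the laws. Suppose that the same function $U$ is a two-shock solution near $t=0$ for two forces $B$ and $\tilde B$ vanishing at $t=0$. By \eqref{path}, $\partial_t(B-\tilde B)=0$ away from the shocks. By Sard's theorem, almost every line $x={\rm const.}$ meets the shocks in a discrete set of times. Hence $B=\tilde B$ near $t=0$, by continuity. Thus the path of $U$ near $t=0$ determines $\mu$. By inner regularity, the laws for different $\mu$ are carried by disjoint $\sigma$-compact subsets of $C([0,T];L^1_{\rm loc})$. \qed

\section{Smooth Initial Data: Proof of Theorem \ref{T1}}\label{S7}
We now consider Case II without a force, and solve backward in time from $U_0$. The decay estimate below is a one-dimensional version of the argument of Grassin-Serre \cite{GS} for expanding flows.

\begin{proposition}\label{Pback}
For some $T_1>0$, the Euler equations have a bounded solution on $[-T_1,0]\times\R$ that equals $U_0$ at $t=0$ and is smooth, with positive density, for $x\ne0$. The functions $\rho$, $\rho^\theta$, and $u$ belong to $C^\infty([-T_1,0)\times\R)$.
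\end{proposition}

\begin{proof}
We replace $(t,u)$ by $(-t,-u)$ and solve forward. This reverses the signs in the first two relations of \eqref{data}. Away from $x=0$, the usual local theory applies. By symmetry, it suffices to consider small $x>0$. The proof has three steps.

\smallskip
\textbf{1}. Fix a small $x_0>0$. Put $L=|\log x_0|$, $\delta=x_0/L$, $u_*=u(0,x_0)$, and $q_*=\partial_xu(0,x_0)$. By \eqref{data}, $u_*\sim\Gamma_0/L$ and $\delta q_*\sim\Gamma_0/L^3$. Introduce $(r,z)$ and $e_\pm$ by
$$
x=x_0+u_*t+\delta(1+q_*t)z,\qquad r=\log(1+q_*t),\qquad w_\pm=u_*+\delta q_*\big(z+e_\pm(r,z)\big).
$$
The Euler equations become
\begin{equation}\label{back}
\partial_re_\pm+\lambda_\pm(e)\,\partial_ze_\pm=-\lambda_\pm(e),\qquad
\lambda_\pm(e)=\frac{1+\theta}{2}e_\pm+\frac{1-\theta}{2}e_\mp .
\end{equation}
By \eqref{data}, the $C^1$ norm of $e(0,\cdot)$ on $[-1,1]$ tends to zero as $x_0\to0$. By \eqref{temp}, its $C^j$ norm is at most $C_jL^{C_j}$. We cut it off outside $[-\frac12,\frac12]$ and solve \eqref{back} on $\R$.

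\smallskip
\textbf{2}. The right-hand side of \eqref{back} is diagonally dominant, with margin
$$
\theta_0=\tfrac{1+\theta}{2}-\tfrac{|1-\theta|}{2}=\min\{1,\theta\}.
$$
Along characteristics, the rate of change of $\partial_ze_\pm$ is $-\lambda_\pm(\partial_ze)(1+\partial_ze_\pm)$. Hence, for small $x_0$, the solution is global and
$$
\|e(r)\|_{C^1}\le \exp(-\theta_0r/2)\,\|e(0)\|_{C^1}.
$$
For $j\ge2$, the equation for $\partial_z^je$ has the same linear part. Its other terms are either bounded by $C_j|\partial_ze||\partial_z^je|$, or are products of two derivatives of lower order. By induction and the Gr\"onwall inequality,
\begin{equation}\label{decay}
\|e(r)\|_{C^j}\le C_jL^{C_j}\exp(-\theta_0r/2).
\end{equation}

The characteristics move by $o(1)$ in $z$ over all times. Hence the solution for $|z|\le\frac14$ is not affected by the cut-off. Since $u(0,\cdot)$ is increasing, the rays $x=x_0+u_*t$ do not cross, and they fill a right neighborhood of the line $x=0$. By uniqueness, the solutions constructed around these rays fit together.

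With $\bar e=(e_++e_-)/2$, we also have
$$
(\partial_r+\bar e\,\partial_z)\log\rho=-1-\partial_z\bar e .
$$
Thus $\rho>0$. By \eqref{temp} and \eqref{decay}, $|\partial_z^j\log\rho|\le C_jL^{C_j}$ for $j\ge1$ and $|z|\le\frac14$.

\smallskip
\textbf{3}. Let $t$ lie in a compact subset of $(0,T_1]$. We have
$$
w_\pm-\frac xt=\delta q_*e_\pm-\frac{x_0+\delta z}{t},\qquad
\frac{1}{\delta(1+q_*t)}\le CL^3,\qquad \exp(-r)\le CL^2x_0 .
$$
On the ray $z=0$, we have $x\sim\Gamma_0t/L$, while $x_0=\exp(-L)$. By \eqref{decay},
$$
\Big|\partial_x^j\Big(w_\pm-\frac xt\Big)\Big|\le C_jL^{C_j}\exp(-\theta_0L/2).
$$
The right-hand side tends to zero faster than any power of $x$. Hence $u-x/t$ and $\rho^\theta$ vanish to infinite order as $x\to0+$. So does $\rho$, by the bounds on the derivatives of $\log\rho$. The odd extension of $u$ and the even extensions of $\rho^\theta$ and $\rho$ are therefore $C^\infty$ in $x$. The equations give smoothness in $t$.
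\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take the solution of Proposition \ref{Pback} at $t=-T_1$ as the initial datum. By finite speed of propagation, it equals $(\rho_\infty,0)$ for large $|x|$. On $[-T_1,0]$, every weak entropy \eqref{weak} is conserved for $x\neq0$. The entropy and its flux tend to zero at $x=0$, so the entropy is conserved in the sense of distributions.

On $[0,T]$, continue with the deterministic solutions $U^\mu$ of Theorem \ref{T2}, Case II. At time $T$, the density and the velocity are bounded. For such data, the vanishing viscosity method gives a global bounded solution that satisfies \eqref{EI}, including its initial term, for all the pairs \eqref{weak}; see \cite{DiP,LPT,LPS}. We use this solution for $t\ge T$.

Adding the entropy inequalities on the three time intervals shows that each concatenation is a global entropy solution. These solutions are pairwise distinct on $(0,T]$. A translation of time by $T_1$ completes the proof.
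\end{proof}

\end{document}
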